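\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Fro}{\mathrm{F}}

\title{The Optimal Rate of Preconditioned Splitting Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, how fast a splitting algorithm can be when it is free to choose its preconditioners. We introduce a Peaceman--Rachford iteration that averages its resolvents over a Gaussian cloud and uses the same samples to correct its preconditioner. For arbitrary maximal monotone operators of total dimension $N$, coupled by an arbitrary linear constraint, its residual decays like $(1-c/\sqrt N)^k$ with an absolute constant $c>0$. Only the existence of a solution and a bound on its norm are required. The iteration count of interior-point methods is thus attained for every monotone inclusion, without smoothness, barriers or error bounds. Conversely, for the sum of two operators we show that no method improves on this rate by more than logarithmic factors, even if it is randomized and evaluates polynomially many resolvents per iteration with arbitrary, possibly degenerate, preconditioners. Up to such factors, the number of iterations needed for relative residual $\varepsilon$ is $\min\{1/\varepsilon,\sqrt N\log(1/\varepsilon)\}$.
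\end{abstract}

\section{Introduction}

This paper is about the choice of the preconditioner in splitting methods for monotone inclusions. For $i=1,\dots,n$ let $A_i$ be a maximal monotone operator on $\R^{d_i}$. Put $N=d_1+\dots+d_n$ and $A=A_1\times\dots\times A_n$, and let $V$ be a linear subspace of $\R^N$. We consider the problem
\begin{equation}\label{eq:problem}
\text{find } (x,y)\in V\times V^\perp \text{ such that: } y\in Ax .
\end{equation}
If $V$ is the diagonal of $(\R^d)^n$, this is the inclusion $0\in(A_1+\dots+A_n)\zeta$. If $V$ is the range of $\zeta\mapsto(L_1\zeta,\dots,L_n\zeta)$, it is $0\in\sum_iL_i^TA_iL_i\zeta$. We measure the quality of a pair $(x,y)\in V\times V^\perp$ by the residual
\[
\res(x,y):=|x-J_A(x+y)|,\qquad J_A:=(I+A)^{-1},
\]
where $|\cdot|$ is the Euclidean norm. It vanishes exactly at solutions, and it does not depend on any preconditioner.

Let $M$ be symmetric, positive definite and block diagonal, and let $P_V^M$ be the $M$-orthogonal projection onto $V$. The standard splitting scheme for \eqref{eq:problem} is
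\begin{equation}\label{eq:DRS}
\begin{cases}
p^{k}=(M+A)^{-1}(Mx^k+y^k),\\
x^{k+1}=x^k+2\lambda P_V^M(p^k-x^k),\\
y^{k+1}=y^k-2\lambda M(I-P_V^M)(p^k-x^k).
\end{cases}
\end{equation}
For $\lambda=1/2$ this is Douglas--Rachford splitting (\textsf{DRS}), and for $\lambda=1$ it is Peaceman--Rachford splitting \cite{LM,Spingarn}. In the language of Bredies, Chenchene, Lorenz and Naldi \cite{BCLN}, it is the reduced form of a proximal point method with the degenerate preconditioner
\[
\mathcal M=\begin{bmatrix}M&-I\\-I&M^{-1}\end{bmatrix}.
\]
When a solution exists, \textsf{DRS} converges for every $M$, but its speed depends heavily on this choice. Already for two lines in the plane its linear rate is the cosine of their angle \cite{BBNPW}, which can be arbitrarily close to one.

\subsection{Motivation}
The framework of \cite{BCLN} turns the design of a splitting method into the choice of a preconditioner. It tells us which choices lead to convergence, and it gives linear rates under a strong monotonicity condition. It leaves open what the best choice can achieve. Can a method find its own preconditioner, from the resolvent values it observes, so that it converges linearly on \emph{all} problems at one common rate? If so, what is the best such rate? We answer both questions.

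\subsection{Related work}
Splitting schemes with fixed coefficients are by now well understood; see \cite{Ryu,MT,BCN,ACGN}. Metrics that optimize a linear rate bound are known under strong convexity and smoothness \cite{GB}. Adaptive stepsizes and variable metrics are studied in \cite{HYW,XFG,LT,LMN}. The convergence proofs there require the changes to be summable in a suitable sense, and they give no problem-independent linear rate.

Two kinds of problem-independent bounds are available. Halpern's iteration reaches relative residual $\varepsilon$ in $O(1/\varepsilon)$ steps \cite{Lieder}, which is optimal for fixed-point problems of large dimension \cite{PR}. Cutting-plane methods, applied to the Peaceman--Rachford map, need $O(N\log(1/\varepsilon))$ steps \cite{HKS}. To our knowledge, the latter was the best linear rate known for general operators.

The count $O(\sqrt N\log(1/\varepsilon))$ is familiar from interior-point methods \cite{Renegar,NN}. These need derivatives of a self-concordant barrier and, for monotone operators, a smoothness condition relative to that barrier \cite[Chapter 7]{NN}. In principle one could apply the universal barrier of \cite{NN} to the epigraphs of the Fitzpatrick functions of the $A_i$. That requires global knowledge of the operators, and we know of no way to extract it from a bounded number of rounds of resolvent calls. For convex minimization with small blocks, the method of \cite{DJLPY} uses a nearly linear total number of subgradient calls, at the price of integrating over convex bodies between calls.

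Several ideas used below have appeared elsewhere. Choosing a stepsize so that an averaged derivative of the reflected resolvent vanishes is the principle of vector approximate message passing \cite{RSF}, a relative of expectation propagation \cite{Minka}. Its connection with Peaceman--Rachford splitting is observed in \cite{Manoel}. Path-following methods that tolerate errors in every block are developed in \cite{CLS,LSZ}. Our lower bound uses the hidden random chains of Nemirovski \cite{Nem}, distributes the links alternately between two terms as in \cite{AS,WS}, and adapts the wall function of Bubeck, Jiang, Lee, Li and Sidford \cite{BJLLS}.\subsection{Contribution}
In Section~\ref{sec:abstract} we introduce a variant of \eqref{eq:DRS} that adjusts its own preconditioner. If \eqref{eq:problem} has a solution of norm at most $D$, its iterates satisfy
\[
\res(x^k,y^k)\le 6D\,\bigl(1-c/\sqrt N\bigr)^k
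\]
with an absolute constant $c$ (Theorem~\ref{thm:main}). An iteration consists of one linear system and one batch of preconditioned resolvents, which can be evaluated in parallel. For blocks of bounded dimension, the method is deterministic and calls each resolvent a bounded number of times per iteration. In general it makes $O(d_i^2)$ calls to the $i$-th resolvent, up to a logarithm. The key is a contraction estimate for the joint update of the iterate and the preconditioner (Lemma~\ref{lem:contraction}), whose constant depends neither on the operator nor on the dimension.

In Section~\ref{sec:applications} we specialize the method to sums of operators and to convex minimization. We then prove a lower bound for all methods based on preconditioned resolvents (Theorem~\ref{thm:lower}), which shows that the rate is optimal up to logarithmic factors (Corollary~\ref{cor:complexity}). All results count iterations in exact arithmetic. The constants are explicit, but far from practical.

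\section{Abstract self-preconditioned splitting}\label{sec:abstract}

We begin with a single maximal monotone operator $A$ on $\R^d$. We describe a pair $(x,y)$ by its \emph{Minty coordinates}
\[
u=(z,w):=\tfrac12(x+y,\,x-y),\qquad q(u):=|z|^2-|w|^2=\langle x,y\rangle .
\]
A set is monotone when $q\ge0$ on the differences of its points. By Minty's theorem \cite[Chapters 21 and 23]{BC}, the maximal monotone sets are exactly the graphs $\{(z,Rz):z\in\R^d\}$ of nonexpansive maps $R:\R^d\to\R^d$. For the operator $A$ we have $Rz=J_A(2z)-z$. We also use the regularized sets
\[
G^t:=\{(z,(1-t)Rz):z\in\R^d\},\qquad 0\le t\le 1,
\]
which are maximal monotone as well. Our preconditioners will be the linear changes of coordinates that preserve $q$.

\begin{defi}[Chart]
A \emph{frame} is a matrix $F\in\R^{2d\times 2d}$ with $q\circ F=q$. A \emph{chart} is a triple $(u,F,\sigma)$, where $u\in\R^{2d}$, $F$ is a frame and $\sigma>0$. The \emph{local map} $\varphi$ of a maximal monotone set $G$ in this chart is defined by
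\[
u+\sigma F(\xi,\varphi(\xi))\in G\qquad\text{for all }\xi\in\R^d .
\]
\end{defi}

\begin{prop}\label{prop:local}
The local map is well defined on all of $\R^d$ and nonexpansive. For $G=G^t$, one value of $\varphi$ is obtained from linear algebra and at most one evaluation of $(M+A)^{-1}$. Here $M+M^T$ is positive definite, and $M$ depends only on $F$ and $t$.
\end{prop}

The proof can be found in the appendix. We update frames by multiplying them with
\[
H(K):=\begin{bmatrix}P&K^T\\K&P'\end{bmatrix},\qquad P:=(I+K^TK)^{1/2},\quad P':=(I+KK^T)^{1/2},
\]
where $K\in\R^{d\times d}$. Since $KP=P'K$, the matrix $H(K)$ is a frame.

From now on $\xi$ is a standard Gaussian vector in $\R^d$, and $\|\varphi\|^2:=\E|\varphi(\xi)|^2$. We identify a pair $(b,B)\in\R^d\times\R^{d\times d}$ with the affine function $b+B\xi$. The orthogonal projection onto affine functions is
\[
\Pi\varphi=\bigl(\E\varphi(\xi),\ \E\varphi(\xi)\xi^T\bigr),\qquad\text{and we put}\quad \varphi^\perp:=\varphi-\Pi\varphi .
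\]
For Lipschitz $\varphi$, integration by parts gives $\E\varphi(\xi)\xi^T=\E\nabla\varphi(\xi)$. Besides $\|(b,B)\|^2=|b|^2+\|B\|_\Fro^2$, where $\|\cdot\|_\Fro$ is the Frobenius norm, we need the weighted norm
\[
\|(b,B)\|_*^2:=\tfrac32|b|^2+\|B\|_\Fro^2 .
\]

\begin{defi}[Centered chart]
Let $\omega:=10^{-3}$. A chart is \emph{centered} for $G$ if the local map of $G$ satisfies $\|\Pi\varphi\|_*\le\omega$.
\end{defi}

\begin{example}
Let $A$ be the normal cone operator of $[0,\infty)$, so that $Rz=|z|$. The frame $F$ that acts as $(x,y)\mapsto(\gamma^{1/2}x,\gamma^{-1/2}y)$ corresponds to the stepsize $\gamma$ and preserves the graph. If $u=\sigma F(z_0,w_0)$, then $\varphi(\xi)=|z_0+\xi|-w_0$, and $\Pi\varphi=0$ exactly when $z_0=0$ and $w_0=\sqrt{2/\pi}$. In the original variables this says $x>0$, $-xy=2\sigma^2/\pi$ and $\gamma=-x/y$. These are the central path condition and the primal-dual scaling of linear programming.
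\end{example}

\subsection{On centered charts}

We use only the following facts about the Gaussian measure.

\begin{lemma}\label{lem:gauss}
Let $\varphi:\R^d\to\R^d$ be nonexpansive and $\Pi\varphi=(b,B)$. Then
\begin{align}
\|K^T\varphi^\perp\|^2&\le\tfrac12\|K\|_\Fro^2&&\text{for all }K\in\R^{d\times d},\label{eq:poincare}\\
|\E\varphi(\xi+h)-b-Bh|&\le|h|^2&&\text{for all }|h|\le1.\label{eq:shift}
\end{align}
\end{lemma}
\begin{proof}
Fix a unit vector $a$, and let $f=\sum_{j\ge0}f_j$ be the expansion of $f=\langle a,\varphi\rangle$ into Hermite polynomials of degree $j$. Then $\sum_jj\,\E f_j^2=\E|\nabla f|^2\le1$; see \cite[Chapter 1]{Bogachev}. Hence
\[
\E\langle a,\varphi^\perp\rangle^2=\sum_{j\ge2}\E f_j^2\le\tfrac12 .
\]
Applying this to the columns of $K$ gives \eqref{eq:poincare}. Next, since $\varphi^\perp$ is orthogonal to affine functions,
\[
\E\varphi(\xi+h)-b-Bh=\E\varphi^\perp(\xi+h)=\E\Bigl[\varphi^\perp(\xi)\bigl(e^{\langle h,\xi\rangle-|h|^2/2}-1-\langle h,\xi\rangle\bigr)\Bigr].
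\]
The scalar factor has second moment $e^{|h|^2}-1-|h|^2\le|h|^4$. Testing with $a$ and using the Cauchy--Schwarz inequality gives \eqref{eq:shift}.
\end{proof}

The first consequence is that the origin of a centered chart is almost monotonically related to the whole graph.

\begin{lemma}\label{lem:enlarge}
If $(u,F,\sigma)$ is centered for a maximal monotone set $G$, then $q(u-p)\ge-3d\sigma^2$ for all $p\in G$.
\end{lemma}
\begin{proof}
We must show that $|\varphi(\zeta)|^2\le|\zeta|^2+3d$ for all $\zeta\in\R^d$. Choose $h$ with $|h|=1/2$ and $\zeta=2|\zeta|h$, and put $\alpha:=|\zeta|-1/2\ge-1/2$. By \eqref{eq:shift}, $|\E\varphi(\xi+h)|\le\frac32\omega+\frac14\le\frac12$. Therefore
\[
|\varphi(\zeta)|\le\tfrac12+\E|\zeta-h-\xi|\le\tfrac12+\sqrt{\alpha^2+d}.
\]
Squaring and subtracting $|\zeta|^2=(\alpha+\frac12)^2$, we obtain
\[
|\varphi(\zeta)|^2-|\zeta|^2\le d+\sqrt{\alpha^2+d}-\alpha\le d+\sqrt d+1\le3d.\qedhere
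\]
\end{proof}

The next lemma is the core of the analysis. Moving the origin by $(h,v)$ and the frame by $H(K)$ subtracts $(v,K)$ from $\Pi\varphi$, up to an error that is strictly smaller than $(h,K)$.

\begin{lemma}[Contraction]\label{lem:contraction}
Let $(u,F,\sigma)$ be centered for a maximal monotone set $G$, with local map $\varphi$. Let $h,v\in\R^d$, $K\in\R^{d\times d}$ and $\theta\ge0$ be such that $\|(h,K)\|_*$, $\|(v,K)\|_*$ and $\theta\sqrt d$ are at most $\omega$. Let $\psi$ be the local map of $G$ in the chart
\[
\bigl(u+\sigma F(h,v),\ FH(K),\ (1-\theta)\sigma\bigr).
\]
Then
\[
\|\Pi\psi-\Pi\varphi+(v,K)\|_*\le\tfrac9{10}\|(h,K)\|_*+2\theta\sqrt d .
\]
\end{lemma}
\begin{proof}
Put $s:=1-\theta$, $a:=\|(h,K)\|_*$, $\kappa:=\|K\|_\Fro$ and $E:=\|\Pi\psi\|_*$. Note that $|h|,\kappa\le a\le\omega$. The point of $G$ with coordinates $(\xi,\psi(\xi))$ in the new chart has coordinates $(Z,W)$ in the old one, where
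\[
Z=h+sP\xi+sK^T\psi(\xi),\qquad W=v+sK\xi+sP'\psi(\xi).
\]
Thus $W=\varphi(Z)$. We estimate the affine function
\[
X:=\Pi(W-\varphi)=(v,sK)+sP'\,\Pi\psi-\Pi\varphi
\]
and its mean $X_0=\E[\varphi(Z)-\varphi(\xi)]$ separately. Write
\[
Z-\xi=h+sK^T\psi^\perp+Y,\qquad Y:=(sP-I)\xi+sK^T\Pi\psi .
\]
Since $\|P-I\|_\Fro\le\kappa^2/2$, we have $\|Y\|\le\theta\sqrt d+\kappa^2/2+\kappa E$.

First, $\varphi$ is nonexpansive and $\psi^\perp$ has mean zero. So \eqref{eq:poincare}, applied to $\psi$, gives
\[
\|X\|\le\|Z-\xi\|\le\bigl(|h|^2+\tfrac12\kappa^2\bigr)^{1/2}+\|Y\| .
\]
Second, by \eqref{eq:poincare}, \eqref{eq:shift} and centeredness,
\[
|X_0|\le\|Z-\xi-h\|+|\E\varphi(\xi+h)-\E\varphi(\xi)|\le\frac{\kappa}{\sqrt2}+\|Y\|+2\omega a .
\]
Now $\|X\|_*^2=\|X\|^2+\frac12|X_0|^2$ and $|h|^2+\frac34\kappa^2\le\frac34a^2$. The triangle inequality in $\R^2$ therefore yields
\[
\|X\|_*\le\tfrac{\sqrt3}{2}\,a+\tfrac54\|Y\|+2\omega a .
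\]

The quantity we want to bound is
\[
g:=\Pi\psi-\Pi\varphi+(v,K)=X+\theta(0,K)+(I-sP')\Pi\psi ,
\]
and $\|I-sP'\|_\op\le\theta+\kappa^2/2$. Collecting terms and using $\kappa,\theta\le\omega=10^{-3}$, we find
\begin{equation}\label{eq:gbound}
\|g\|_*\le0.871\,a+1.25\,\theta\sqrt d+(1.3\,a+\theta)E .
\end{equation}
In particular $E\le2\omega+\|g\|_*\le4.2\,\omega+2.3\,\omega E$, so that $E\le5\omega$. Inserting this bound into \eqref{eq:gbound} proves the claim.
\end{proof}

Some operators, such as $A=0$, have no centered chart. This is the reason for working with $G^t$. We now control the effect of decreasing $t$.

\begin{lemma}\label{lem:reg}
Let $0<t\le1$, $\rho>0$, $\sigma=\rho\sqrt t$ and $0\le\theta\le1$. Let the chart $(u,F,\sigma)$, with $u=(z,w)$, be centered for $G^t$. Put $t':=(1-\theta)^2t$, and let $\varphi$ and $\widetilde\varphi$ be the local maps of $G^t$ and $G^{t'}$ in this chart. Then
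\[
\|\Pi\widetilde\varphi-\Pi\varphi\|_*\le10\,\theta c,\qquad\text{where}\quad c:=\sqrt d+\frac{|z|+|R0|}{\rho}.
\]
\end{lemma}
\begin{proof}
Let $F_{11},F_{12},F_{21},F_{22}$ be the blocks of $F$, and let $\Sigma:=\operatorname{diag}(I,-I)$. From $F^T\Sigma F=\Sigma$ we get $F^{-1}=\Sigma F^T\Sigma$ and $F\Sigma F^T=\Sigma$. Hence
\[
F_{11}F_{11}^T=I+F_{12}F_{12}^T,\qquad F_{11}^TF_{11}=I+F_{21}^TF_{21},\qquad F_{22}^TF_{22}=I+F_{12}^TF_{12}.
\]
So every block of $F$ and of $F^{-1}$ has operator norm at most $\|F_{11}\|_\op$.

Write $p(\xi):=u+\sigma F(\xi,\varphi(\xi))\in G^t$. Its first component is $Z(\xi)=z+\sigma(F_{11}\xi+F_{12}\varphi(\xi))$. Since $(1-t)R$ is $(1-t)$-Lipschitz,
\[
t\,|Z(\xi)-Z(\xi')|^2\le q\bigl(p(\xi)-p(\xi')\bigr)\le\sigma^2|\xi-\xi'|^2 .
\]
Thus $Z$ is $\rho$-Lipschitz, and its mean derivative $\sigma(F_{11}+F_{12}\E\nabla\varphi)$ has operator norm at most $\rho$. As $\|\E\nabla\varphi\|_\op\le\omega$, it follows that
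\[
\|F_{11}\|_\op\le1.002\,t^{-1/2}.
\]
By \eqref{eq:poincare} with $K=I$ we have $\|\varphi\|^2\le\omega^2+d/2\le d$. Consequently
\[
\|R\circ Z\|\le|R0|+|z|+2.004\,\rho\sqrt d\le2.004\,\rho c .
\]

The point $p(\xi)+(0,(t-t')RZ(\xi))$ lies in $G^{t'}$, and $0\le t-t'\le2\theta t$. Its coordinates in the chart are $(\xi+\alpha,\varphi(\xi)+\beta)$, where
\[
|\alpha|,|\beta|\le\sigma^{-1}\|F_{11}\|_\op\,2\theta t\,|RZ(\xi)|\le2.004\,\theta\,|RZ(\xi)|/\rho .
\]
Since $\widetilde\varphi$ is nonexpansive, $|\widetilde\varphi(\xi)-\varphi(\xi)|\le|\alpha|+|\beta|$. Hence $\|\widetilde\varphi-\varphi\|\le8.1\,\theta c$, and it remains to use $\|\cdot\|_*\le\sqrt{3/2}\,\|\cdot\|$ on affine functions.
\end{proof}

\subsection{The self-preconditioned splitting algorithm}

We return to problem \eqref{eq:problem}. Let $R_i$ and $G_i^t$ be the objects attached to $A_i$, and put $R:=R_1\times\dots\times R_n$. Let $\cL$ be the subspace $V\times V^\perp$, written in Minty coordinates. It has dimension $N$, and
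\begin{equation}\label{eq:L}
|z|=|w|\quad\text{and}\quad\res(x,y)=|w-Rz|\qquad\text{for all }(z,w)\in\cL .
\end{equation}
Given frames $F_1,\dots,F_n$, the pairs $(h,v)\in\R^N\times\R^N$ with
\begin{equation}\label{eq:linear}
\bigl(F_i(h_i,v_i)\bigr)_{i=1}^n\in\cL
\end{equation}
form a subspace of dimension $N$ on which $|h|=|v|$. So for each $v$ the linear system \eqref{eq:linear} has exactly one solution $h$, and this solution satisfies $|h|=|v|$.

\paragraph{Self-preconditioned splitting (\textsf{SPS})}
Given $D>0$, put
\[
\eta:=10^{-5},\quad\theta:=\frac{10^{-7}}{\sqrt N},\quad\rho:=\frac D{\sqrt N},\quad\sigma_k:=\rho(1-\theta)^k,\quad t_k:=(1-\theta)^{2k}.
\]
Start from $u_i^0=0$, $F_i^0=I$ and $\ell_i^0=0$. At iteration $k$, write $u_i^k=(z_i^k,w_i^k)$, and let $\varphi_i^k$ be the local map of $G_i^{t_k}$ in the chart $(u_i^k,F_i^k,\sigma_k)$.
\begin{enumerate}
\item \emph{Resolvents.} For each $i$, compute a pair $\widehat e_i$ with
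\begin{equation}\label{eq:accuracy}
\|\widehat e_i-\Pi\varphi_i^k\|_*\le\eta .
\end{equation}
\item \emph{Relaxation.} Put $(v_i,K_i):=\lambda_i\widehat e_i$, where $\lambda_i$ is the largest number in $[0,1]$ with $\lambda_i\|\widehat e_i\|_*\le\ell_i^k$.
\item \emph{Coupling.} Solve \eqref{eq:linear} for $h$, with the frames $F_i^k$.
\item \emph{Update.} With $c_i:=\sqrt{d_i}+(|z_i^k|+|R_i0|)/\rho$, set
\[
u_i^{k+1}=u_i^k+\sigma_kF_i^k(h_i,v_i),\qquad F_i^{k+1}=F_i^kH(K_i),\qquad\ell_i^{k+1}=\tfrac{15}{16}\|(h_i,K_i)\|_*+13\,\theta c_i .
\]
\end{enumerate}
By construction $u^k\in\cL$, that is, $x^k:=z^k+w^k\in V$ and $y^k:=z^k-w^k\in V^\perp$. The vectors $R_i0=J_{A_i}0$ are computed once.

\begin{remark}
Take the frames that act as $(x_i,y_i)\mapsto(M_i^{-1/2}x_i,M_i^{1/2}y_i)$ and drop the regularization. If we replace $\widehat e_i$ by $(\varphi_i^k(0),0)$ and fix $\lambda_i=\lambda$, the update of $u^k$ becomes \eqref{eq:DRS}. So \textsf{SPS} is a relaxed Peaceman--Rachford iteration with averaged resolvents, in which the mean derivative of the local map corrects the preconditioner. The bounds $\ell_i^k$ prevent estimation errors of size $\eta$ in many blocks from adding up to a long step.
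\end{remark}

The accuracy required in \eqref{eq:accuracy} is a constant, independent of $k$, $n$ and $N$. The following proposition, proved in the appendix, gives its cost.

\begin{prop}\label{prop:sampling}
Let $\varphi:\R^d\to\R^d$ be nonexpansive with $|\E\varphi(\xi)|\le1$. A pair $\widehat e$ with $\|\widehat e-\Pi\varphi\|_*\le\eta$ can be computed
\begin{enumerate}
\item from the values of $\varphi$ on a finite set that depends only on $d$;
\item for any $\delta\in(0,1)$, with probability at least $1-\delta$, from the values of $\varphi$ at $O(d^2\log(2/\delta))$ independent Gaussian points.
\end{enumerate}
\end{prop}

\subsection{Linear convergence}

\begin{theorem}[Universal linear rate]\label{thm:main}
Let $A_1,\dots,A_n$ be maximal monotone, and assume that \eqref{eq:problem} has a solution with $|(x^*,y^*)|\le D$. Then all charts generated by \textsf{SPS} are centered for the corresponding sets $G_i^{t_k}$, and for every $k\ge0$
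\[
|(x^k,y^k)-(x^*,y^*)|\le6D,\qquad\res(x^k,y^k)\le6D\Bigl(1-\frac{10^{-7}}{\sqrt N}\Bigr)^k .
\]
The statements at index $k$ use \eqref{eq:accuracy} only at the iterations before $k$.
\end{theorem}
\begin{proof}
Put $e_i^k:=\Pi\varphi_i^k$ and $\ell^k:=(\ell_1^k,\dots,\ell_n^k)$. We prove by induction that
\begin{equation}\label{eq:invariant}
\|e_i^k\|_*\le49\eta+\tfrac{24}{25}\ell_i^k\quad\text{for all }i,\qquad|\ell^k|\le2\cdot10^{-4}.
\end{equation}
This holds for $k=0$, because $t_0=1$ gives $\varphi_i^0=0$. Assume that it holds at $k$. Then $\|e_i^k\|_*\le7\cdot10^{-4}$, so the charts are centered.

We first derive the two asserted bounds at $k$. Write $t=t_k$ and $u^k=(z,w)$. Let $(z^*,w^*)$ be the Minty coordinates of the solution, so that $w^*=Rz^*$ and $|z^*|=|w^*|\le D/2$. We sum Lemma~\ref{lem:enlarge} over the blocks and use $N\sigma_k^2=D^2t$. This gives
\begin{equation}\label{eq:enlarge}
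|w-(1-t)Rz'|^2\le|z-z'|^2+3D^2t\qquad\text{for all }z'\in\R^N .
\end{equation}
By \eqref{eq:L}, $\Delta:=|z-z^*|=|w-w^*|$. If $\Delta>0$, the choice $z'=(z+z^*)/2$ yields
\begin{align*}
\Delta&\le|w-(1-t)Rz'|+(1-t)|Rz'-Rz^*|+t|w^*|\\
&\le\Bigl(\frac\Delta2+\frac{3D^2t}{\Delta}\Bigr)+(1-t)\frac\Delta2+\frac{tD}2 .
\end{align*}
Hence $\Delta^2\le6D^2+D\Delta$, that is, $\Delta\le3D$. This is the first bound, since $|(x^k,y^k)-(x^*,y^*)|=2\Delta$. It also shows that $|z|$ and $|Rz|$ are at most $3.5D$. Taking $z'=z$ in \eqref{eq:enlarge}, we obtain the second bound:
\[
\res(x^k,y^k)=|w-Rz|\le D\sqrt{3t}+3.5\,Dt\le6D\sqrt t .
\]

We turn to \eqref{eq:invariant} at $k+1$. Since $|R0|\le|w^*|+|z^*|\le D$, the vector $c=(c_1,\dots,c_n)$ satisfies $|c|\le6\sqrt N$. Thus $\theta|c|\le6\cdot10^{-7}$. Put $a_i:=\|(h_i,K_i)\|_*$. From $|h|=|v|$ and the choice of $\lambda_i$ we get
\[
\sum_ia_i^2=\sum_i\|(v_i,K_i)\|_*^2\le|\ell^k|^2 .
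\]
Therefore $|\ell^{k+1}|\le\frac{15}{16}\cdot2\cdot10^{-4}+78\cdot10^{-7}\le2\cdot10^{-4}$.

Next we claim that
\begin{equation}\label{eq:relax}
\|e_i^k-(v_i,K_i)\|_*\le49\eta .
\end{equation}
Put $E:=\|e_i^k\|_*$. By \eqref{eq:accuracy}, the left-hand side is at most $(1-\lambda_i)E+\lambda_i\eta$. This settles the cases $\lambda_i=1$ and $E\le49\eta$. In the remaining case $\lambda_i\ge\ell_i^k/(E+\eta)$ and $(E-\eta)/(E+\eta)\ge24/25$. Then \eqref{eq:invariant} gives
\[
E-\lambda_i(E-\eta)\le E-\tfrac{24}{25}\ell_i^k\le49\eta .
\]

Finally, let $\widetilde e_i$ be the affine part of the local map of $G_i^{t_{k+1}}$ in the chart $(u_i^k,F_i^k,\sigma_k)$. Lemma~\ref{lem:reg} gives $\|\widetilde e_i-e_i^k\|_*\le10\,\theta c_i\le6\cdot10^{-6}$, so this chart is centered for $G_i^{t_{k+1}}$ too. The numbers $a_i$, $\|(v_i,K_i)\|_*$ and $\theta\sqrt{d_i}$ are at most $\omega$. Hence Lemma~\ref{lem:contraction} applies to $G_i^{t_{k+1}}$ and gives
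\[
\|e_i^{k+1}-\widetilde e_i+(v_i,K_i)\|_*\le\tfrac9{10}a_i+2\theta c_i .
\]
Together with \eqref{eq:relax}, these two estimates show that
\[
\|e_i^{k+1}\|_*\le49\eta+\tfrac9{10}a_i+12\,\theta c_i\le49\eta+\tfrac{24}{25}\ell_i^{k+1}.\qedhere
\]
\end{proof}

\begin{corollary}[Complexity]\label{cor:upper}
Under the assumptions of Theorem~\ref{thm:main}, let $\varepsilon,\delta\in(0,1/2]$. Then \textsf{SPS} reaches $\res\le\varepsilon D$ within
\[
k=O\bigl(\sqrt N\log(1/\varepsilon)\bigr)
\]
iterations. Each iteration solves one system \eqref{eq:linear} and evaluates one batch of preconditioned resolvents, whose arguments are all known at the start of the iteration. The number of calls per iteration to the resolvent of $A_i$ can be taken to be either
\begin{enumerate}
\item a constant depending only on $d_i$, in which case the method is deterministic; or
\item $O(d_i^2\log(nk/\delta))$, in which case it succeeds with probability at least $1-\delta$.
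\end{enumerate}
\end{corollary}
\begin{proof}
As long as all earlier estimates satisfy \eqref{eq:accuracy}, the current charts are centered, so Proposition~\ref{prop:sampling} applies. In the randomized case we use it with failure probability $\delta/(nk)$ and take a union bound. Proposition~\ref{prop:local} converts values of local maps into resolvent calls.
\end{proof}

\begin{remark}
Overestimating $D$ affects the number of iterations only through a logarithm. Since the iterates are bounded and $\res$ is continuous, their distance to the solution set tends to zero. A rate for that distance would need an error bound, which we have not assumed.
\end{remark}

\section{Application to splitting algorithms}\label{sec:applications}

\paragraph{Sums of operators}
For $0\in(A_1+\dots+A_n)\zeta$ in $\R^d$ we have $N=nd$, and \textsf{SPS} needs $O(\sqrt{nd}\log(1/\varepsilon))$ iterations. With $p^k:=J_A(x^k+y^k)$ and $g^k:=x^k+y^k-p^k$ we have $g_i^k\in A_ip_i^k$ and $|p^k-x^k|=|g^k-y^k|=\res(x^k,y^k)$. So the points $p_i^k$ reach consensus, and $\sum_ig_i^k$ tends to zero, at the rate of Theorem~\ref{thm:main}.

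\paragraph{Convex minimization}
For general operators, the matrices $M$ in Proposition~\ref{prop:local} need not be symmetric. For subdifferentials they can be kept symmetric, so that only proximal maps in Euclidean metrics are evaluated.

\begin{prop}\label{prop:convex}
In the setting of Theorem~\ref{thm:main}, let $A_i=\partial f_i$ with $f_i$ proper, convex and lower semicontinuous, and put $f(x):=\sum_if_i(x_i)$. In step 1 of \textsf{SPS}, replace the matrix part of $\widehat e_i$ by its symmetric part. Then \eqref{eq:accuracy} is preserved, and all resolvents are evaluated with symmetric positive definite $M$. Moreover, $p^k:=\operatorname{prox}_f(x^k+y^k)$ satisfies
\[
\operatorname{dist}(p^k,V)\le6D(1-\theta)^k,\qquad\bigl|f(p^k)-\min\nolimits_Vf\bigr|\le78D^2(1-\theta)^k .
\]
\end{prop}

We give the proof in the appendix.

\paragraph{Composite problems with small blocks}
Consider the minimization of $\sum_if_i(L_i\zeta)$, where the dimensions $d_i$ are bounded. This covers linear and convex quadratic programs, generalized linear models with separable penalties, and discrete total variation problems. Here \textsf{SPS} is deterministic, and an iteration costs $O(1)$ proximal evaluations per term and one weighted least-squares problem. This is the order of cost of one step of \eqref{eq:DRS} with a new metric. If all $d_i=1$, the preconditioner is simply one stepsize per coordinate. The rate involves neither the matrices $L_i$ nor any property of the $f_i$ other than convexity.

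\subsection{Optimality of the rate}

We now take $n=2$ and $d_1=d_2=d$, and let $V$ be the diagonal.

\begin{defi}[Preconditioned splitting method]
A \emph{method with $k$ rounds of width $S$} proceeds as follows. In each round it chooses at most $S$ queries $(i,M,c)$, where $i\in\{1,2\}$, $c\in\R^d$, and $M\in\R^{d\times d}$ is such that $M+M^T$ is positive semi-definite. For each query it receives an element of $(M+A_i)^{-1}c$, if there is one. After $k$ rounds it outputs a pair in $V\times V^\perp$. The queries and the output are arbitrary measurable functions of a random seed and of the answers from earlier rounds.
\end{defi}

There is no restriction on memory or computation, and $M$ may be degenerate or even zero. In the instances below every query has exactly one answer.

\begin{theorem}[Lower bound]\label{thm:lower}
There is an absolute constant $C_0$ with the following property. Let $T,p,S\ge1$ be integers, $D>0$ and $d\ge C_0T^2\log(2pTS)$. For every method with $pT$ rounds of width $S$ there are strongly monotone, Lipschitz continuous $A_1,A_2:\R^d\to\R^d$ such that the solution of \eqref{eq:problem} has norm at most $D$, and with probability at least $1/2$ the output satisfies
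\[
\res\ge D\,(600\,T)^{1-2p}.
\]
\end{theorem}

The proof nests $p$ copies of an instance that resists for $T$ rounds. We first describe one copy. Put
\[
m:=4T,\qquad\delta:=\frac1{8m},\qquad\kappa:=1-\frac1{4m},\qquad[s]:=\min\{\max\{s,0\},1\}.
\]
For orthonormal $v=(v_1,\dots,v_m)$ in $\R^d$ and $1\le j\le m$, define the seminorm
\[
\nu_j(z):=\max\bigl\{\langle g,z\rangle:\ |g|\le1,\ |\langle g,v_l\rangle|\le\delta\text{ for all }l\le j\bigr\}
\]
and the maps
\begin{align*}
C_{1,j}(z)&:=\kappa\sum_{1\le l<j,\ l\text{ odd}}\bigl[\langle v_l,z\rangle-\delta\nu_j(z)\bigr]v_{l+1},\\
C_{2,j}(z)&:=v_1+\kappa\sum_{1\le l<j,\ l\text{ even}}\bigl[\langle v_l,z\rangle-\delta\nu_j(z)\bigr]v_{l+1}.
\end{align*}
They depend only on $v_1,\dots,v_j$, and their values have norm at most $\sqrt{m/2}$. We call $z$ \emph{$j$-blind} if $\nu_m(z)=\nu_j(z)$ and $\langle v_l,z\rangle\le\delta\nu_m(z)$ for all $l>j$.

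\begin{lemma}\label{lem:chain}
The following statements hold.
\begin{enumerate}
\item Every $C_{i,j}$ is $(1-\frac1{5m})$-Lipschitz. In particular, there is a unique pair $(a_1,a_2)$ with $a_2=C_{1,m}(a_1)$ and $a_1=C_{2,m}(a_2)$.
\item If $z$ is $j$-blind and $i+j$ is odd, then $C_{i,m}(z)=C_{i,j}(z)$.
\item If $z$ is $j$-blind and $j\le m/2$, then $|z-a_i|>\sqrt m/4$ for $i=1,2$.
\item Let $v$ be uniformly distributed. Conditionally on $v_1,\dots,v_j$, any fixed $z$ fails to be $j$-blind with probability at most $4m\exp(-(d-m)\delta^2/2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\zeta\in\R^d$, let $\zeta'$ be its projection onto the span of $v_1,\dots,v_j$, and put $\zeta'':=\zeta-\zeta'$. Then
\begin{equation}\label{eq:wall}
|\zeta''|\le\nu_j(\zeta)\le\delta\sqrt m\,|\zeta'|+|\zeta''| .
\end{equation}

1. By \eqref{eq:wall} and the Cauchy--Schwarz inequality,
\begin{align*}
\kappa^{-1}|C_{i,j}(z+\zeta)-C_{i,j}(z)|&\le|\zeta'|+\delta\sqrt m\,\nu_j(\zeta)\\
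&\le(1+\delta^2m)|\zeta'|+\delta\sqrt m\,|\zeta''|\le(1+2\delta^2m)|\zeta| .
\end{align*}
Since $2\delta^2m=\frac1{32m}$, the Lipschitz constant is at most $1-\frac1{5m}$. The pair $(a_1,a_2)$ is given by Banach's fixed point theorem.

2. The terms with $l>j$ vanish, those with $l<j$ agree, and by parity there is no term with $l=j$.

3. We have $a_1=\sum_{l\text{ odd}}\alpha_lv_l$ and $a_2=\sum_{l\text{ even}}\alpha_lv_l$, with $\alpha_l\in[0,1]$ and $\alpha_1=1$. Hence $\nu_m(a_i)\le\delta m=1/8$ and $\alpha_{l+1}\ge\alpha_l-\frac1{4m}-\frac1{64m}$. It follows that $\alpha_l\ge0.7$ for all $l$. Suppose that $|z-a_i|\le\sqrt m/4$. Then $\delta\nu_m(z)\le\delta(1/8+\sqrt m/4)\le0.1$. There are $m/4$ indices $l>m/2$ with the parity of $i$, and each satisfies $\langle v_l,a_i-z\rangle\ge0.6$. This gives $|z-a_i|\ge0.3\sqrt m$, a contradiction.

4. Fix a maximizer $g$ in the definition of $\nu_j(z)$. By \eqref{eq:wall}, $z$ is $j$-blind as soon as $|\langle v_l,g\rangle|\le\delta$ and $|\langle v_l,z\rangle|\le\delta|z''|$ for all $l>j$. Each such $v_l$ is uniform on the unit sphere of a space of dimension $d-j$. On that sphere, a cap $\{\langle\cdot,e\rangle\ge\delta\}$ with $|e|=1$ has measure at most $\exp(-(d-j)\delta^2/2)$ \cite[Lemma 2.2]{Ball}. A union bound concludes the proof.
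\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By scaling the graphs, we may assume that $D=3\sqrt m$.

\emph{Making room near the solution.} Put
\[
r_1:=\frac{\sqrt m}4,\qquad r_0:=\frac{r_1}{50m},\qquad r_2:=80m^{3/2},\qquad\varrho:=\frac{r_0}{r_2}=\frac1{16000\,m^2}.
\]
Let $\chi(z):=[2-2|z|/r_2]$. Let $\pi_i$ be the radial map about $a_i$ that sends the ball $B(a_i,r_0)$ to $a_i$, is the identity outside $B(a_i,r_1)$, and interpolates the radius linearly in between. Its Lipschitz constant is $r_1/(r_1-r_0)\le1+\frac1{40m}$. Define
\[
E_i:=\chi\cdot(C_{i,m}\circ\pi_i).
\]
Multiplication by $\chi$ adds at most $2\sqrt m/r_2=\frac1{40m}$ to the Lipschitz constants. Hence $E_i$ and all maps $\chi C_{i,j}$ are $(1-\frac1{7m})$-Lipschitz, and they vanish outside $B(0,r_2)$. Moreover, $E_1=a_2$ on $B(a_1,r_0)$ and $E_2=a_1$ on $B(a_2,r_0)$.

\emph{Nesting.} Draw $p$ independent uniformly distributed orthonormal systems $v^1,\dots,v^p$, and mark the corresponding objects with a superscript. Put $R_i^{p+1}:=0$ and
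\begin{equation}\label{eq:nest}
R_i^s(z):=E_i^s(z)+\varrho\,R_i^{s+1}\bigl((z-a_i^s)/\varrho\bigr),\qquad s=p,\dots,1 .
\end{equation}
By induction, $R_i^s$ vanishes outside $B(0,r_2)$ and is $(1-\frac1{7m})$-Lipschitz. Indeed, the second term vanishes outside $B(a_i^s,r_0)$, and the first is constant on that ball.

Let $A_i$ be the operator whose graph in Minty coordinates is that of $R_i:=R_i^1$. Since $R_i$ is a strict contraction, $A_i$ is everywhere defined, strongly monotone and Lipschitz continuous. The points $\bar a_i:=\sum_s\varrho^{s-1}a_i^s$ satisfy $R_1\bar a_1=\bar a_2$, $R_2\bar a_2=\bar a_1$ and $|\bar a_i|\le\sqrt m$. So \eqref{eq:problem} is solved by
\[
x^*=(\bar a_1+\bar a_2,\ \bar a_1+\bar a_2),\qquad y^*=(\bar a_1-\bar a_2,\ \bar a_2-\bar a_1),
\]
and $|(x^*,y^*)|^2=4|\bar a_1|^2+4|\bar a_2|^2\le D^2$.

\emph{Truncation.} Let $R_i^{s,j}$ be the map $R_i^1$ that results from \eqref{eq:nest} when $R_i^s$ is replaced by $\chi C_{i,j}^s$. It is again a strict contraction, and it depends only on $v^1,\dots,v^{s-1}$ and $v_1^s,\dots,v_j^s$. For an argument $z$ of $R_i$, put $z^{(1)}:=z$ and $z^{(s+1)}:=(z^{(s)}-a_i^s)/\varrho$. Parts 2 and 3 of Lemma~\ref{lem:chain} give
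\begin{equation}\label{eq:agree}
R_i(z)=R_i^{s,j}(z)\quad\text{if $z^{(s)}$ is $j$-blind for $v^s$, $j\le m/2$ and $i+j$ is odd.}
\end{equation}
Indeed, $z^{(s)}$ then lies outside $B(a_i^s,r_1)$, where $\pi_i^s$ is the identity and the deeper levels contribute nothing.

\emph{Simulation.} We run the method against a modified oracle. In round $(s-1)T+\tau$, where $1\le\tau\le T$, queries to $A_i$ are answered with the operator defined by $R_i^{s,j}$, with $j=2\tau$ for $i=1$ and $j=2\tau-1$ for $i=2$. An answer $x$ to $(i,M,c)$ determines a graph point $(x,c-Mx)$, whose first Minty coordinate we call $z$. By induction over the rounds, $z^{(s)}$ is a function of the seed, of $v^1,\dots,v^{s-1}$ and of $v_1^s,\dots,v_j^s$.

The output of the simulation has the form $((x,x),(y,-y))$. Put $z_1:=(x+y)/2$ and $z_2:=(x-y)/2$, and regard $z_1$ as an argument of $R_1$. Then $z_1^{(p)}$ is a function of the seed, of $v^1,\dots,v^{p-1}$ and of $v_1^p,\dots,v_{m/2}^p$.

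Consider the event that, for every answer, $z^{(s)}$ is $j$-blind for $v^s$, and that $z_1^{(p)}$ is $(m/2)$-blind for $v^p$. By part 4 of Lemma~\ref{lem:chain}, it fails with probability at most
\[
4m(pTS+1)\exp\Bigl(-\frac{d-m}{128m^2}\Bigr),
\]
which is at most $1/2$ if $C_0$ is large enough. On this event, \eqref{eq:agree} shows that every simulated graph point belongs to the true graph. Answers are unique, so the simulation coincides with the true run. Part 3 of Lemma~\ref{lem:chain} then gives
\[
|z_1-\bar a_1|=\varrho^{p-1}|z_1^{(p)}-a_1^p|\ge\varrho^{p-1}\sqrt m/4 .
\]
The map $(z_1,z_2)\mapsto(R_2z_2,R_1z_1)$ is a $(1-\frac1{7m})$-contraction with fixed point $(\bar a_1,\bar a_2)$. Therefore
\[
\res=\bigl(|z_2-R_1z_1|^2+|z_1-R_2z_2|^2\bigr)^{1/2}\ge\frac{|z_1-\bar a_1|}{7m}\ge\frac{D\varrho^{p-1}}{84m}\ge D\,(600\,T)^{1-2p}.
\]
This holds with probability at least $1/2$ over the instance and the seed. By Fubini's theorem, it holds with probability at least $1/2$ over the seed for some fixed instance.
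\end{proof}

\begin{corollary}[Complexity of preconditioned splitting]\label{cor:complexity}
Let $0<\varepsilon\le1/1200$. Let $k(d,S,\varepsilon)$ be the least number of rounds in which a method of width $S$ achieves $\res\le\varepsilon D$ with probability at least $2/3$, for all pairs of maximal monotone operators on $\R^d$ having a solution of norm at most $D$. Put $\Lambda:=\log(2dS\log(1/\varepsilon))$. There are absolute constants $c,C>0$ such that, whenever $d\ge C\Lambda$ and $S\ge Cd^2\Lambda$,
\[
c\,\min\Bigl\{\frac1\varepsilon,\ \frac{\sqrt d\,\log(1/\varepsilon)}{\Lambda^{3/2}}\Bigr\}\ \le\ k(d,S,\varepsilon)\ \le\ C\,\min\Bigl\{\frac1\varepsilon,\ \sqrt d\,\log(1/\varepsilon)\Bigr\}.
\]
\end{corollary}
\begin{proof}
The second upper bound is Corollary~\ref{cor:upper}. For the first, let $U$ be the reflection in $V$, so that $\cL=\{(z,Uz)\}$ and $\res=|z-URz|$. The map $UR$ is nonexpansive and fixes $z^*$. Halpern's iteration $z^{k+1}=\frac{k+1}{k+2}URz^k$ with $z^0=0$ therefore satisfies $|z^k-URz^k|\le2|z^*|/(k+1)$ \cite{Lieder}.

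For the lower bound, take
\[
T:=\Bigl\lfloor\min\Bigl\{\frac1{1200\,\varepsilon},\ \sqrt{\frac d{C_0\Lambda}}\Bigr\}\Bigr\rfloor\ge1,
\]
and let $p\ge1$ be the largest integer with $(600\,T)^{1-2p}>\varepsilon$. Then
\[
\frac{\log(1/\varepsilon)}{3\log(600\,T)}\le p\le\log(1/\varepsilon).
\]
In particular $\log(2pTS)\le\Lambda$, so Theorem~\ref{thm:lower} gives $k(d,S,\varepsilon)>pT$. If the first term attains the minimum in the definition of $T$, we use $p\ge1$. Otherwise we use the lower bound on $p$ and $\log(600\,T)=O(\Lambda)$.
\end{proof}

\begin{remark}
For large blocks, a deterministic method cannot attain this rate with a bounded number of calls per round. Take $p=1$ in the proof of Theorem~\ref{thm:lower}, and answer the queries to $A_2$ first in each round. Instead of drawing $v_l$ at random, choose it when it is first needed, orthogonal to all points $z$ recorded so far and to their maximizers $g$. The last $m/2$ vectors are chosen after the output. All recorded points are then blind, and the construction only needs $d\ge4T+2(TS+1)$. So $\res\ge D/(600\,T)$ persists up to $T$ of order $d/S$.
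\end{remark}

\section{Conclusions}

A splitting method can find its own preconditioner, and doing so gives one linear rate for all monotone inclusions of a given dimension. For two operators this rate is optimal up to logarithmic factors. In the worst case, no choice of preconditioners improves on the order $1/k$ during roughly the first $\sqrt N$ iterations; from then on, every $O(\sqrt N)$ iterations of \textsf{SPS} halve the bound on the residual. Three questions remain open: (i) whether the factor $\sqrt{nd}$ for a sum of $n$ operators can be reduced to $\sqrt d$ up to logarithms, and what the best rate is for small blocks, which our lower bound does not address; (ii) whether a long-step version of \textsf{SPS}, with few samples and realistic constants, is competitive in practice; (iii) whether the logarithmic gap in Corollary~\ref{cor:complexity} can be closed.

\section*{Appendix}

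\begin{proof}[Proof of Proposition~\ref{prop:local}]
The affine bijection $p\mapsto\sigma^{-1}F^{-1}(p-u)$ multiplies the value of $q$ on differences by $\sigma^{-2}$. It therefore maps $G$ onto a maximal monotone set, which by Minty's theorem is the graph of a nonexpansive map $\varphi$ on $\R^d$.

To evaluate $\varphi(\xi)$ for $G^t$, we intersect $G^t$ with the affine plane $\{u+\sigma F(\xi,\zeta):\zeta\in\R^d\}$. The form $q$ is negative definite on the direction space of this plane. For $t=1$ the intersection is a matter of linear algebra. For $t<1$ we apply $(z,w)\mapsto(z,w/(1-t))$, which maps $G^t$ onto the graph of $A$ and does not increase $q$. The image plane has dimension $d$, and $\langle x,y\rangle<0$ for all nonzero vectors of its direction space. It is thus of the form $\{Mx+y=c\}$, with $M+M^T$ positive definite and $M$ depending only on $F$ and $t$. It meets the graph of $A$ at $x=(M+A)^{-1}c$.
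\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sampling}]
1. Fix a measurable map $\pi:\R^d\to\R^d$ with finite range and $\E|\pi(\xi)-\xi|^2\le\eta^2/4$. Then $\widehat e:=\Pi(\varphi\circ\pi)$ is a fixed linear function of finitely many values of $\varphi$, and
\[
\|\widehat e-\Pi\varphi\|_*\le\sqrt{3/2}\,\|\varphi\circ\pi-\varphi\|\le\eta .
\]

2. The random pair $Y:=(\varphi(\xi),\varphi(\xi)\xi^T)$ has mean $\Pi\varphi$. Comparing with an independent copy of $\xi$ gives $|\varphi(\xi)|\le1+(|\xi|^2+d)^{1/2}$. Hence
\[
\E\|Y\|_*^2\le2\,\E\bigl[(1+d+|\xi|^2)(\tfrac32+|\xi|^2)\bigr]=4d^2+12d+3\le19d^2 .
\]
By Chebyshev's inequality, the average of $\lceil684\,d^2/\eta^2\rceil$ independent copies of $Y$ is within $\eta/3$ of $\Pi\varphi$ with probability at least $3/4$. Form $\lceil8\log(1/\delta)\rceil$ independent such averages. By Hoeffding's inequality, with probability at least $1-\delta$ more than half of them are within $\eta/3$ of $\Pi\varphi$. In that case some average is within $2\eta/3$ of more than half of the averages, and any average with this property is within $\eta$ of $\Pi\varphi$.
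\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:convex}]
We fix a block and drop its index. By Moreau's theorem, proximal maps are exactly the nonexpansive gradients of convex functions \cite{Moreau}. So a maximal monotone set is the graph of a subdifferential if and only if its map $R$ is a gradient field. In particular, each $G^t$ is the graph of a subdifferential.

We show by induction that each frame $F^k$ acts as $(x,y)\mapsto(Cx,C^{-T}y)$ for some invertible $C$. Such maps preserve the class of graphs of subdifferentials, and so do translations and scalings. Hence the local map $\varphi^k$ is a gradient field, and $\E\nabla\varphi^k$ is symmetric. Symmetrizing the estimate therefore does not increase its error. For symmetric $K$ we have $P=P'$ and $(P+K)(P-K)=I$, and $H(K)$ acts as $(x,y)\mapsto((P+K)x,(P-K)y)$. So $F^{k+1}$ has the required form, with $C(P+K)$ in place of $C$.

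For such a frame, the plane in the proof of Proposition~\ref{prop:local} has direction space $\{y=-M_0x\}$, where $M_0=(CC^T)^{-1}$. In Minty coordinates this is $\{z=Xw\}$, with the symmetric matrix $X=(I+M_0)^{-1}(I-M_0)$. The rescaling of $w$ replaces $X$ by $(1-t)X$. This matrix is symmetric, and hence so is $M$.

Finally, we return to the product space and drop the index $k$. Put $\epsilon:=\res(x,y)=|p-x|$ and $g:=x+y-p\in\partial f(p)$, so that $|g-y|=\epsilon$ and $\operatorname{dist}(p,V)\le\epsilon$. The point $x^*$ minimizes $f$ on $V$, since $y^*\in\partial f(x^*)\cap V^\perp$. Theorem~\ref{thm:main} gives $|y|\le7D$ and $|p-x^*|\le|x+y-x^*-y^*|\le6D$. By convexity and orthogonality,
\[
-D\epsilon\le\langle y^*,p-x\rangle\le f(p)-f(x^*)\le\langle g-y,p-x^*\rangle+\langle y,p-x\rangle\le13D\epsilon .
\]
It remains to insert $\epsilon\le6D(1-\theta)^k$.
\end{proof}

\end{document}
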